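\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\ee}{\mathbf e}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\title{The admissible singularities of H\"ormander--Mikhlin Schur multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
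\begin{document}
\maketitle
\vspace{-3em}
\begin{abstract}
We determine the closed null sets that can replace the diagonal in the
H\"ormander--Mikhlin theorem for Schur multipliers of Conde-Alonso,
Gonz\'alez-P\'erez, Parcet and Tablate. They are exactly the sets on which
both coordinate projections are regular in the sense of David and Semmes.
We also prove a form of the theorem with no metric and no derivatives.
A bounded matrix with ordered rows and columns multiplies every Schatten
class $S_p$, $1<p<\infty$, provided that, for some $t$, every $t\times t$
grid of intervals has a cell on which it is a contractive multiplier of
bounded operators. This characterizes the families of interval rectangles
on which $S_p$ boundedness can be tested. Both results follow from an
elementary BMO interpolation theorem for finite matrices, whose constants
have optimal order and which has a weak type $(1,1)$ counterpart.
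\end{abstract}

\section{Introduction}\label{sec:introduction}
The classical H\"ormander--Mikhlin theorem permits the symbol of a Fourier
multiplier to be singular at one point. Its matrix form, due to
Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT}, permits the
symbol of a Schur multiplier to be singular along the diagonal. If
\begin{equation}\label{eq:hms}
 |\partial_x^\alpha m(x,y)|+|\partial_y^\alpha m(x,y)|
 \le |x-y|^{-|\alpha|},\qquad |\alpha|\le\lfloor n/2\rfloor+1,
\end{equation}
then the map $M_m$ that multiplies kernels by $m$ is completely bounded on
$S_p(L^2(\RR^n))$ for $1<p<\infty$. Mei \cite{Mei} recently derived the
one-dimensional BMO endpoint from a pointwise domination of Poisson
variances, and passed to $S_p$ by the semigroup interpolation theory of
\cite{JM}. Tian \cite{Tian} proved the weak type $(1,1)$ endpoint in every
dimension. These proofs are tied to the diagonal, either through conjugation
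by characters or through a filtration of block-diagonal algebras.

We ask which singularities are admissible in such a theorem, and we answer
the question in two settings. The first is metric. Replace $|x-y|$ in
\eqref{eq:hms} by the distance to a closed null set
$E\subset\RR^n\times\RR^n$. Theorem~\ref{thm:singular} shows that all the
resulting symbols are bounded on $S_p$, for one $p\ne2$ or equivalently for
all $1<p<\infty$, if and only if there is a number $d$ such that
\[
 \text{each horizontal or vertical strip of width $r$ meets $E$ within
 $d$ cubes of side $r$.}
\]
In that case, with $p^*=\max\{p,p/(p-1)\}$,
\[
 \|M_m\|_{S_p\to S_p}\le C_n\,p^*d^{|1/p-1/2|},\qquad
 \|M_m\|_{S_1\to S_{1,\infty}}\le C_n\sqrt d .
\]
Such a set can be purely unrectifiable. For scalar Fourier multipliers on the
line, singular sets were characterized by Bakas et al.\ \cite{BCDFPV} through
a multiscale Zygmund property, which is arithmetic and admits infinite
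lacunary sets. For Schatten classes the answer is geometric and independent
of $p$.

The second setting uses only an ordering of the rows and of the columns.
Suppose that $|m|\le1$ and that, whenever $I_1<\dots<I_t$ and $J_1<\dots<J_t$
are intervals, at least one restriction $m|_{I_i\times J_j}$ is a contractive
Schur multiplier for the operator norm. Theorem~\ref{thm:grid} states that
\[
 \|M_m\|_{S_p\to S_p}\le C_t\,p^*,\qquad 1<p<\infty,
\]
and that no weaker way of testing on interval rectangles suffices.
Macaev's theorem on triangular truncation is contained in the case $t=2$,
and the one-dimensional theorem of \cite{CGPT,Mei} in the case $t=5$, up to
normalization. In contrapositive form, this is a statement about arbitrary
bounded symbols: failure on some $S_p$ forces arbitrarily large grids in
which every cell has arbitrarily large multiplier norm. It follows that the
removable sets for Schur multipliers are exactly the sets that omit a
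permutation pattern.

Both theorems rest on one estimate for finite matrices. The diagonal is
replaced by an increasing family of patterns of bounded degree. These
patterns are not algebras, so they define no martingale. They are, however,
bimodules over two separate filtrations, one on the rows and one on the
columns, and this is enough to stop a matrix by an orthogonal projection.
We use Cuculescu's projections \cite{Cuc} as in Randrianantoanina's weak type
theorem \cite{Ran}. The closest precedent is \cite[Section 4]{Tian}, which
treats block-diagonal patterns and symbols of bounded rank across the cuts of
a tree. Obtaining atoms as differences of stopped martingales is a classical
idea; see \cite{CRX} for noncommutative martingales. The factor $\sqrt d$ is
familiar from the multi-frequency decomposition of Nazarov, Oberlin and
Thiele \cite{NOT}. On the combinatorial side, we adapt the merging procedure
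of Guillemot and Marx \cite{GM} and of the theory of twin-width
\cite{TW1,TW4}, and we use Geneson's extension \cite{Gen} of the
Marcus--Tardos theorem \cite{MT}.

Section~\ref{sec:finite} proves the estimates for finite matrices, without
semigroups or martingale inequalities. Section~\ref{sec:singular} treats
singular sets and Section~\ref{sec:grid} treats ordered index sets.
Appendix~\ref{app:kernels} contains the standard passage from matrices to
kernels.

\section{H\"ormander--Mikhlin theory for finite matrices}\label{sec:finite}

Let $X$ and $Y$ be finite sets of rows and columns. For a matrix $Z$ on
$X\times Y$, write $s_j(Z)$ for its singular values, $\|Z\|_p$ for its
Schatten norms, and $\|Z\|_{1,\infty}=\sup_jj\,s_j(Z)$. We write $1_A$ for a
coordinate projection, and $[Z]_R$ for the matrix obtained by setting the
entries outside $R\subset X\times Y$ equal to zero. For a symbol $m$ put
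$M_mZ=(m(x,y)Z_{xy})$ and
\[
 \gamma(m)=\inf\Bigl\{\sup_x\|u_x\|\sup_y\|v_y\|:
 m(x,y)=\langle u_x,v_y\rangle\Bigr\},
\]
where the vectors lie in a Hilbert space. By Grothendieck's theorem,
$\gamma(m)$ is the norm of $M_m$ both for the operator norm and for the trace
norm \cite[Theorem 5.1]{Pisier}.

To amplify a symbol is to repeat its rows and columns; this changes neither
$\gamma$ nor the rank. For a symbol on arbitrary index sets, let
$\|m\|_{(p)}$ and $\|m\|_{(1,\infty)}$ be the suprema of the $S_p\to S_p$ and
$S_1\to S_{1,\infty}$ norms over all amplifications of all finite submatrices.
Thus $\|m\|_{(p)}$ is the completely bounded norm. Lower bounds will come from
the Fourier matrix $\Phi_q=(e^{2\pi ijk/q})_{j,k=1}^q$. Testing on
$\overline{\Phi_q}$ and on the matrix of ones gives
\begin{equation}\label{eq:fourier}
 \|M_{\Phi_q}\|_{S_p\to S_p}\ge q^{|1/p-1/2|}.
\end{equation}

\begin{definition}\label{def:system}
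Let $\cP_0,\dots,\cP_L$ and $\cQ_0,\dots,\cQ_L$ be partitions of $X$ and $Y$,
each a refinement of the next. A \emph{$k$-block} is a set $A\times B$ with
$A\in\cP_k$ and $B\in\cQ_k$. These partitions, together with sets
\[
 \emptyset=N_0\subset N_1\subset\dots\subset N_{L+1}=X\times Y,
\]
form a \emph{scale system of width at most $d$} if, for $0\le k\le L$,
\begin{itemize}
\item $N_k$ is a union of $k$-blocks;
\item each class of $\cP_k$ or $\cQ_k$ is a side of at most $d$ of the
$k$-blocks contained in $N_{k+1}$.
\end{itemize}
Its \emph{far rectangles} are the product sets $(A\times Y)\setminus N_k$ and
$(X\times B)\setminus N_k$, where $A\in\cP_k$, $B\in\cQ_k$ and $0\le k\le L$.
\end{definition}

Fix such a system, with $d\ge1$, for the rest of the section. Taking maxima
over far rectangles $F$, define
\[
 \|Z\|_{\BMO}=\max_F\|[Z]_F\|_\infty,\qquad
 \omega_m(r)=\max_F\ \min_{\rank m'\le r}\gamma(m|_F-m'),\quad r\ge0.
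\]
The far rectangles with $k=0$ cover $X\times Y$, so $\sup|m|\le\omega_m(0)$.
Moreover,
\begin{equation}\label{eq:domination}
 \|[M_mZ]_F\|_\infty\le\gamma(m|_F)\,\|[Z]_F\|_\infty .
\end{equation}
This rectangle-by-rectangle domination takes the place of the variance
inequality in \cite{Mei}. Testing on matrices supported in one far rectangle
shows that $\omega_m(0)$ is exactly the norm of $M_m$ on $\BMO$.

\subsection{Stopped projections and atoms}
A \emph{stopping pair} $\ee$ consists of orthogonal projections
$e_0\ge\dots\ge e_L$ on $\ell_2(X)$ and $f_0\ge\dots\ge f_L$ on $\ell_2(Y)$,
such that $e_k$ commutes with $1_A$ for $A\in\cP_k$, and $f_k$ commutes with
$1_B$ for $B\in\cQ_k$. Its \emph{cost} is
\[
 \kappa(\ee)=\tr(1-e_L)+\tr(1-f_L).
\]
Stopping pairs are ordered termwise. The termwise infimum of a family of
stopping pairs is a stopping pair, and its cost is at most the sum of the
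costs. If $R$ is a union of $k$-blocks, then
\begin{equation}\label{eq:module}
 [e_iZf_j]_R=e_i[Z]_Rf_j,\qquad i,j\le k .
\end{equation}
The sets $\Delta_k=N_{k+1}\setminus N_k$ partition $X\times Y$, and
$\Delta_k$ is a union of $k$-blocks. Define
\[
 \Pi_\ee Z=\sum_{k=0}^L[e_kZf_k]_{\Delta_k}.
\]
By \eqref{eq:module}, the summands are orthogonal projections of $S_2$ with
mutually orthogonal ranges. Hence $\Pi_\ee$ is an orthogonal projection.
Also $\Pi_\ee\Pi_{\ee'}=\Pi_\ee$ if $\ee\le\ee'$, and $\Pi_\ee$ is the
identity if $\kappa(\ee)=0$.

\begin{lemma}[The atomic part]\label{lem:atoms}
For every stopping pair $\ee$ and every matrix $Z$, one can write
$Z-\Pi_\ee Z=\sum_\alpha h_\alpha$, where each $h_\alpha$ is supported in a
far rectangle and
\[
 \sum_\alpha\rank h_\alpha\le\kappa(\ee),\qquad
 \sum_\alpha\|h_\alpha\|_1\le\sqrt{2\kappa(\ee)}\,\|Z\|_2 .
\]
\end{lemma}
\begin{proof}
Put $e_{-1}=f_{-1}=1$, and let $N_j^c=\bigcup_{k\ge j}\Delta_k$ be the
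complement of $N_j$. Summation by parts gives
\[
 Z-\Pi_\ee Z=\sum_{k=0}^L[Z-e_kZf_k]_{\Delta_k}
 =\sum_{j=0}^L\bigl[(e_{j-1}-e_j)Zf_{j-1}+e_jZ(f_{j-1}-f_j)\bigr]_{N_j^c}.
\]
For $A\in\cP_j$ let $\pi_{j,A}=1_A(e_{j-1}-e_j)$. These are mutually
orthogonal projections, with sum $1-e_L$. The first terms above split into the
matrices
\[
 h_{j,A}=[\pi_{j,A}Zf_{j-1}]_{N_j^c}=\pi_{j,A}[Zf_{j-1}]_{N_j^c}.
\]
Each is supported in $(A\times Y)\setminus N_j$, has rank at most
$\tr\pi_{j,A}$, and satisfies $\|h_{j,A}\|_2\le\|\pi_{j,A}Z\|_2$. By
Cauchy--Schwarz,
\[
 \sum_{j,A}\|h_{j,A}\|_1\le\sum_{j,A}(\tr\pi_{j,A})^{1/2}\|\pi_{j,A}Z\|_2
 \le\bigl(\tr(1-e_L)\bigr)^{1/2}\|Z\|_2 .
\]
Split the second terms in the same way on the right, using the projections
$1_B(f_{j-1}-f_j)$, and add the two estimates.
\end{proof}

The width is used only in the next lemma.

\begin{lemma}[The stopped part]\label{lem:stopped}
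For every matrix $Z$ and every $\lambda>0$, there is a stopping pair
$\tilde\ee$ with $\kappa(\tilde\ee)\le2\|Z\|_1/\lambda$ such that
\[
 \|\Pi_\ee Z\|_2\le2\bigl(d\lambda\|Z\|_1\bigr)^{1/2}
 \qquad\text{for all stopping pairs }\ee\le\tilde\ee .
\]
\end{lemma}
\begin{proof}
Write $Z=a^{1/2}wb^{1/2}$, with $a=|Z^*|$, $b=|Z|$ and $\|w\|_\infty\le1$.
Starting from $\tilde e_{-1}=1$, apply Cuculescu's construction:
\[
 c_k=\sum_{A\in\cP_k}1_A\tilde e_{k-1}a\tilde e_{k-1}1_A,\qquad
 \tilde e_k=\tilde e_{k-1}-\mathbf 1_{(\lambda,\infty)}(c_k).
\]
The matrix $c_k$ commutes with every $1_A$, $A\in\cP_k$, and is supported
under $\tilde e_{k-1}$. Thus $\tilde e_k$ is a projection of the required
kind, and $1_A\tilde e_ka\tilde e_k1_A\le\lambda$. Furthermore,
\[
 \lambda\tr(\tilde e_{k-1}-\tilde e_k)
 \le\tr\bigl((\tilde e_{k-1}-\tilde e_k)c_k\bigr)
 =\tr\bigl((\tilde e_{k-1}-\tilde e_k)a\bigr).
\]
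Summing gives $\lambda\tr(1-\tilde e_L)\le\|Z\|_1$. Construct $\tilde f_k$
from $b$ in the same way. This defines $\tilde\ee$ and bounds its cost.

Now let $\ee\le\tilde\ee$. Since $1_Ae_k=e_k1_A\tilde e_k$, and similarly on
the right,
\begin{equation}\label{eq:height}
 \|1_Ae_ka^{1/2}\|_\infty^2\le\lambda,\qquad
 \|b^{1/2}f_k1_B\|_\infty^2\le\lambda,\qquad A\in\cP_k,\ B\in\cQ_k .
\end{equation}
Put $e_{L+1}=f_{L+1}=0$. Summing by parts in the opposite direction, we get
\begin{equation}\label{eq:parts}
 \Pi_\ee Z=\sum_{j=0}^L\bigl[(e_j-e_{j+1})Zf_j\bigr]_{N_{j+1}}
 +\sum_{j=0}^{L-1}\bigl[e_{j+1}Z(f_j-f_{j+1})\bigr]_{N_{j+1}} .
\end{equation}
By \eqref{eq:module}, which is trivial for $R=N_{L+1}$, the $j$th term of the
first sum has range under $e_j-e_{j+1}$. These terms are therefore orthogonal
in $S_2$. Decompose the $j$th term into the $j$-blocks $A\times B$ contained
in $N_{j+1}$. Each $A$ occurs at most $d$ times, so its squared norm is at most
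\[
 \sum_{A\times B\subset N_{j+1}}
 \|1_A(e_j-e_{j+1})a^{1/2}\|_2^2\,\|b^{1/2}f_j1_B\|_\infty^2
 \le d\lambda\tr\bigl((e_j-e_{j+1})a\bigr).
\]
Hence the first sum in \eqref{eq:parts} has squared norm at most
$d\lambda\|Z\|_1$. The terms of the second sum have orthogonal right supports.
Every $A\in\cP_j$ lies in a class of $\cP_{j+1}$, so \eqref{eq:height} gives
$\|1_Ae_{j+1}a^{1/2}\|_\infty^2\le\lambda$. The same computation, with rows and
columns exchanged, bounds the squared norm of the second sum by
$d\lambda\|Z\|_1$.
\end{proof}

\subsection{The Schatten theorem}
\begin{theorem}\label{thm:width}
Let $T$ be a linear map on the matrices on $X\times Y$ such that
$\|TZ\|_2\le K\|Z\|_2$ and $\|TZ\|_{\BMO}\le K\|Z\|_\infty$. Then
\[
 \|TZ\|_p\le Cp\,d^{1/2-1/p}K\|Z\|_p,\qquad 2\le p<\infty,
\]
with $C$ absolute. Consequently, every symbol satisfies
\begin{equation}\label{eq:width}
 \|m\|_{(p)}\le Cp^*d^{|1/p-1/2|}\,\omega_m(0),\qquad 1<p<\infty .
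\end{equation}
\end{theorem}
\begin{proof}
Assume $K=1$. It suffices to treat $p\ge3$, since the range $2\le p<3$ then
follows by complex interpolation between $S_2$ and $S_3$. We estimate the
adjoint $T^*$ on $S_{p'}$, where $p'=p/(p-1)$. It is contractive on $S_2$, and
the BMO hypothesis gives $\|T^*h\|_1\le\|h\|_1$ whenever $h$ is supported in a
far rectangle.

Fix $Z\neq0$. For $\ell\in\ZZ$, let $Z^\ell$ be the part of its singular value
decomposition with singular values greater than $2^\ell$. Set
\[
 \nu_\ell=\sum_j\min\{2^{-\ell}s_j(Z),\,4^{-\ell}s_j(Z)^2\},
 \qquad\text{so that}\quad
 4^\ell\nu_\ell=2^\ell\|Z^\ell\|_1+\|Z-Z^\ell\|_2^2 .
\]
Apply Lemma~\ref{lem:stopped} to $Z^i$ with $\lambda=2^i/d$, and let
$\ee^\ell$ be the infimum of the resulting pairs over $i\ge\ell$. Write
$\Pi_\ell=\Pi_{\ee^\ell}$. These projections increase with $\ell$, and
\begin{align*}
 \kappa(\ee^\ell)&\le2d\sum_{i\ge\ell}2^{-i}\|Z^i\|_1\le4d\nu_\ell,\\
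 \|\Pi_\ell Z\|_2&\le\|Z-Z^\ell\|_2+2\bigl(2^\ell\|Z^\ell\|_1\bigr)^{1/2}
 \le3\cdot2^\ell\nu_\ell^{1/2}.
\end{align*}
For large $\ell$, $\Pi_\ell$ is the identity. Also $\Pi_\ell Z\to0$ as
$\ell\to-\infty$, because $4^\ell\nu_\ell\le2^\ell\|Z\|_1$. Thus
\[
 Z=\sum_{\ell\in\ZZ}W_\ell,\qquad
 W_\ell=(\Pi_{\ell+1}-\Pi_\ell)Z=(1-\Pi_\ell)\Pi_{\ell+1}Z .
\]
Apply Lemma~\ref{lem:atoms} to $\ee^\ell$ and $\Pi_{\ell+1}Z$. Since
$\nu_{\ell+1}\le\nu_\ell$, we obtain
\begin{equation}\label{eq:pieces}
 \|T^*W_\ell\|_2\le6\cdot2^\ell\nu_\ell^{1/2},\qquad
 \|T^*W_\ell\|_1\le17\sqrt d\,2^\ell\nu_\ell .
\end{equation}

To sum these pieces, let $\|G\|_p\le1$. Put $g(u)=s_j(G)$ for $j-1\le u<j$,
and $\phi(u)=\bigl(u^{-1}\int_0^ug^2\bigr)^{1/2}$. The function $\phi$ is
nonincreasing and dominates $g$. Hardy's inequality in $L^{p/2}$ gives
$\|\phi\|_p^2\le p/(p-2)\le3$. Truncating the singular values of $G$ at height
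$g(u)$, we can write
\[
 G=G_1+G_2,\qquad \|G_1\|_2\le u^{1/2}\phi(u),\qquad
 \|G_2\|_\infty\le\phi(u).
\]
Take $u=d\nu_\ell$ and use \eqref{eq:pieces}:
\[
 |\tr(G^*T^*W_\ell)|\le23\sqrt d\,2^\ell\nu_\ell\,\phi(d\nu_\ell)
 \le\frac{23}{\sqrt d}\,2^\ell\int_0^{d\nu_\ell}\phi .
\]
With $\Theta=\sum_\ell2^\ell\mathbf 1_{(0,d\nu_\ell)}$, it follows that
$\|T^*Z\|_{p'}\le Cd^{-1/2}\|\Theta\|_{p'}$. At each point, the sum defining
$\Theta$ is at most twice its largest term. Therefore
\[
 \|\Theta\|_{p'}^{p'}\le2^{p'}d\sum_\ell2^{\ell p'}\nu_\ell
 \le2^{p'}d\left(\frac1{1-2^{1-p'}}+\frac1{1-2^{p'-2}}\right)\|Z\|_{p'}^{p'}
 \le Cp\,d\,\|Z\|_{p'}^{p'},
\]
where we summed two geometric series and used $p'\le3/2$. As
$1/p'-1/2=1/2-1/p$, this proves the first assertion.

By \eqref{eq:domination}, $T=M_m$ satisfies the hypotheses with
$K=\omega_m(0)$. A Schur multiplier has the same norm on $S_p$ and $S_{p'}$.
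Finally, under amplification the scale system lifts to one with the same width
and the same function $\omega_m$. This proves \eqref{eq:width}.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
The constant in \eqref{eq:width} has optimal order in $p$ and $d\ge2$
simultaneously. Take $X=Y=\{1,\dots,q\}\times\{1,\dots,2^L\}$, with classes
$\{i\}\times A$ for dyadic intervals $A$ of length $2^k$. For $1\le k\le L$,
let $N_k$ consist of the pairs whose second coordinates lie in a common such
interval. The width is at most $2q$. On each far rectangle the symbol
$\Phi_q(i,j)\mathbf 1_{x<y}$ depends on one variable only, so $\omega_m(0)=1$.
For large $L$, its norm on $S_p$ is at least $cp^*q^{|1/p-1/2|}$, by
\eqref{eq:fourier} and the known order of the norm of triangular truncation
\cite{GK}.
\end{remark}

\subsection{The weak type estimate}
\begin{theorem}\label{thm:weak}
For every symbol $m$ and every integer $r\ge1$,
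\[
 \|m\|_{(1,\infty)}\le C\sqrt d\,
 \Bigl(\sqrt r\,\sup|m|+\sum_{i\ge0}\omega_m(2^ir)\Bigr).
\]
In particular, $\|m\|_{(1,\infty)}\le C\sqrt{dr}\,\sup|m|$ if $m$ has rank at
most $r$ on every far rectangle.
\end{theorem}
\begin{proof}
Let $\|Z\|_1=1$, fix $j\ge1$, and put $\lambda=28r/j$. Apply
Lemma~\ref{lem:stopped} to $Z$ at the heights $2^i\lambda$. For $\ell\ge0$,
let $\ee^\ell$ be the infimum of the resulting pairs over $i\ge\ell$, and
write $\Pi_\ell=\Pi_{\ee^\ell}$. Then
\[
 \kappa(\ee^\ell)\le4\cdot2^{-\ell}/\lambda,\qquad
 \|\Pi_\ell Z\|_2\le2(2^\ell d\lambda)^{1/2}.
\]
The cost is an integer, so it vanishes for large $\ell$. Hence
$Z=\Pi_0Z+\sum_{\ell\ge0}W_\ell$, with $W_\ell=(1-\Pi_\ell)\Pi_{\ell+1}Z$.
By Lemma~\ref{lem:atoms}, $W_\ell$ is a sum of matrices $h_\alpha$ supported
in far rectangles, with total rank at most $4\cdot2^{-\ell}/\lambda$ and total
trace norm at most $8\sqrt d$.

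Put $r_\ell=2^{\lfloor\ell/2\rfloor}r$. On the rectangle supporting
$h_\alpha$, write $m=m'+m''$ with $\rank m'\le r_\ell$ and
$\gamma(m'')\le\omega_m(r_\ell)$. Since
$\rank(M_{m'}h_\alpha)\le r_\ell\rank h_\alpha$, summing over $\alpha$ and
$\ell$ gives $M_mZ=G+R+B$, where $G=M_m\Pi_0Z$ and
\[
 \|G\|_2\le2\sqrt{d\lambda}\,\sup|m|,\qquad
 \rank R\le\frac{14r}\lambda=\frac j2,\qquad
 \|B\|_1\le16\sqrt d\sum_{i\ge0}\omega_m(2^ir).
\]
The Weyl inequalities now yield
\[
 s_j(M_mZ)\le s_{\lceil j/4\rceil}(G)+s_{\lceil j/4\rceil}(B)
 \le2j^{-1/2}\|G\|_2+4j^{-1}\|B\|_1 .
\]
Insert the value of $\lambda$. Amplifications are treated as before.
\end{proof}

A matrix has \emph{twin-width at most $d$} \cite{TW1} if one can pass from the
partitions into singletons to the trivial partitions, merging two row classes
or two column classes at each step, so that every class is always a side of at
most $d$ blocks on which the matrix is nonconstant.

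\begin{corollary}\label{cor:twin}
If $|m|\le1$ and $m$ has twin-width at most $d$, then
\[
 \|m\|_{(1,\infty)}\le C\sqrt{d+1},\qquad
 \|m\|_{(p)}\le Cp^*(d+1)^{|1/p-1/2|}.
\]
\end{corollary}
\begin{proof}
Let $N_k$ be the union of the nonconstant blocks after $k$ steps. Each step
merges only one pair, so the width is at most $d+1$. On each far rectangle,
$m$ depends on one variable only. Apply Theorems~\ref{thm:width}
and~\ref{thm:weak}.
\end{proof}

\begin{remark}
A bound on $\omega_m(0)$ alone does not imply weak type $(1,1)$. Let $m$ be
the adjacency matrix of the cube $\{0,1\}^L$, with the dyadic system of
Remark~\ref{rem:sharp} for $q=1$. On a far rectangle, either every column or
every row has at most one nonzero entry, so $\omega_m(0)\le1$. But $M_m$ sends
a matrix of trace norm one to $2^{-L}m$, and a fixed proportion of the
eigenvalues of $m$ have modulus at least $\sqrt L/2$. Thus
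$\|m\|_{(1,\infty)}\ge c\sqrt L$.
\end{remark}

\section{Singular sets}\label{sec:singular}

We use the maximum norm on $\RR^n$ and $\RR^{2n}$, and all cubes have sides
parallel to the axes. Let $E\subset\RR^n\times\RR^n$ be a nonempty closed set
of measure zero, and let $\rho(z)=\dist(z,E)$. Put $s=\lfloor n/2\rfloor+1$.
For $m\in C^s(E^c)$, extended by zero on $E$, define
\[
 \|m\|_E=\sum_{|\alpha|\le s}\ \sup_{E^c}\ \rho^{|\alpha|}
 \bigl(|\partial_x^\alpha m|+|\partial_y^\alpha m|\bigr).
\]
Call $E$ \emph{$d$-regular} if, for every cube $Q\subset\RR^n$, each of the
sets $E\cap(Q\times\RR^n)$ and $E\cap(\RR^n\times Q)$ can be covered by $d$
cubes with the same side length as $Q$. The existence of such a $d$ means that
both coordinate projections of $E$ are regular mappings in the sense of David
and Semmes \cite{DS}. The diagonal is $1$-regular.

\begin{theorem}\label{thm:singular}
If $E$ is $d$-regular, then
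\[
 \|m\|_{(p)}\le C_n\,p^*d^{|1/p-1/2|}\|m\|_E\quad(1<p<\infty),\qquad
 \|m\|_{(1,\infty)}\le C_n\sqrt d\,\|m\|_E .
\]
The same bounds hold for $M_m$ on the Schatten classes over $L^2(\RR^n)$, also
with matrix coefficients.

If $E$ is not $d$-regular for any $d$, then there is an $m\in C^\infty(E^c)$
with
\begin{equation}\label{eq:smooth}
 \sup_{E^c}\rho^{|\beta|}|\partial^\beta m|<\infty
 \qquad\text{for every multi-index }\beta,
\end{equation}
such that $M_m$ is unbounded on $S_p(L^2(\RR^n))$ for every
$p\in(1,\infty)\setminus\{2\}$.
\end{theorem}

\subsection{Proof of sufficiency by Fourier tails}
Fix finite sets $X,Y\subset\RR^n$. Choose a power of two $r_0$ so small that
the dyadic cubes of side $r_0$ separate the points of $X$ and the points of
$Y$. Put $r_k=2^kr_0$, and choose $L\ge1$ with $X\cup Y\subset[-r_L,r_L)^n$.
Let $\cP_k$ and $\cQ_k$ be the partitions induced by the dyadic cubes of side
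$r_k$. For $1\le k\le L$, let $N_k$ be the union of the $k$-blocks whose
dyadic cube $Q\times Q'$ satisfies $\dist(Q\times Q',E)<r_k$. These sets
increase with $k$. Put $N_0=\emptyset$ and $N_{L+1}=X\times Y$.

Suppose that $k<L$ and that a $k$-block, with cube $Q\times Q'$, lies in
$N_{k+1}$. Then $Q\times Q'$ is within distance $3r_k$ of a point of
$E\cap(7Q\times\RR^n)$. This set is covered by $7^nd$ cubes of side $r_k$, so
for fixed $Q$ there are at most $C_nd$ choices of $Q'$. The same holds with
rows and columns exchanged. At level $L$ there are at most $2^n$ classes on
each side. We have therefore defined a scale system of width at most $C_nd$.

Consider a far rectangle $(A\times Y)\setminus N_k$, where $k\ge1$ and
$A=X\cap Q$. For each of its columns $y$, we have $\rho\ge r_k/2$ on
$2Q\times\{y\}$. Let $\psi$ be a smooth function supported in the interior of
$2Q$, equal to $1$ on $Q$, with
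$|\partial^\alpha\psi|\le C_nr_k^{-|\alpha|}$ for $|\alpha|\le s$. Expand on
$2Q$:
\[
 \psi(x)m(x,y)=\sum_{\xi\in\ZZ^n}c_\xi(y)e^{\pi i\xi\cdot x/r_k}.
\]
Parseval's identity gives
$\sum_\xi(1+|\xi|)^{2s}|c_\xi(y)|^2\le C_n\|m\|_E^2$, uniformly in $y$.
For an integer $\Lambda\ge0$, the terms with $|\xi|<\Lambda$ form a symbol of
rank at most $(2\Lambda)^n$. The tail factors through the vectors
\[
 \bigl((1+|\xi|)^{-s}e^{\pi i\xi\cdot x/r_k}\bigr)_{|\xi|\ge\Lambda},\qquad
 \bigl((1+|\xi|)^{s}\,\overline{c_\xi(y)}\bigr)_{|\xi|\ge\Lambda}.
\]
Since $2s-n\ge1$, its $\gamma$ norm is at most
$C_n(1+\Lambda)^{-1/2}\|m\|_E$. Far rectangles of the other type are treated
by expanding in $y$, and those with $k=0$ are single rows or columns. Hence
\[
 \omega_m(r)\le C_n(1+r)^{-1/(2n)}\|m\|_E,\qquad r\ge0 .
\]
Theorems~\ref{thm:width} and~\ref{thm:weak} give the two estimates, and
Lemma~\ref{lem:kernels} transfers them to kernels.\qed

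\subsection{Proof of necessity}
By symmetry, assume that the covering condition fails, for every $d$, on the
strips $Q\times\RR^n$. We embed $\Phi_q$ in a symbol, using $q$ different
scales for its rows and $q$ different parts of $E$ for its columns.

Fix $q$ and put $\varepsilon=4^{-q-1}$. There is a cube $Q$, of side $r$ say,
such that $E\cap(Q\times\RR^n)$ contains $q\varepsilon^{-n}$ points whose
second coordinates are at mutual distance at least $r$. Otherwise a maximal
such family would always give a cover by $2^nq\varepsilon^{-n}$ cubes. Divide
$Q$ into $\varepsilon^{-n}$ equal cubes. By the pigeonhole principle, there
are $x_0\in\RR^n$ and $(x_j,y_j)\in E$, $1\le j\le q$, with
\[
 |x_j-x_0|\le\varepsilon r,\qquad |y_j-y_{j'}|\ge r\quad(j\ne j').
\]
Set $u_i=x_0+4^{-i}r(1,0,\dots,0)$ and $z_{ij}=(u_i,y_j)$ for $1\le i,j\le q$.
Then $\rho(z_{ij})\le\frac54\,4^{-i}r$, while the distance from $z_{ij}$ to
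any other point of this array is at least $\frac34\,4^{-i}r$. Thus
\begin{equation}\label{eq:separated}
 |z-z'|>\tfrac12\max\{\rho(z),\rho(z')\}
\end{equation}
for distinct points $z,z'$ of the array. Since $E$ is null, a small
perturbation of the $u_i$ and $y_j$ moves all the $z_{ij}$ off $E$ and
preserves \eqref{eq:separated}.

Fix a smooth function $\varphi$ supported in the open unit ball of $\RR^{2n}$
and equal to $1$ near the origin. Define
\[
 m_q(z)=\sum_{i,j=1}^q\Phi_q(i,j)\,
 \varphi\!\left(\frac{4(z-z_{ij})}{\rho(z_{ij})}\right).
\]
The summands have disjoint supports by \eqref{eq:separated}. On the support of
the $(i,j)$ term, $\frac34\le\rho/\rho(z_{ij})\le\frac54$. The sequence
$(m_q)$ is therefore bounded in the Fr\'echet space defined by the seminorms
\eqref{eq:smooth}. On the other hand, $m_q=\Phi_q(i,j)$ on $U_i\times V_j$ for
small cubes $U_i\ni u_i$ and $V_j\ni y_j$. Testing on kernels that are constant
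on these products and zero elsewhere, \eqref{eq:fourier} gives
$\|M_{m_q}\|_{S_p\to S_p}\ge q^{|1/p-1/2|}$.

The multiplier norm is the supremum of the continuous seminorms
$m\mapsto|\tr(G^*M_mZ)|$, taken over normalized $G,Z$ of finite rank. By the
Banach--Steinhaus theorem, the symbols bounded on a fixed $S_p$, $p\ne2$, form
a meagre set. Choose $m$ outside these sets for a sequence of exponents
decreasing to $2$. Duality and interpolation with $S_2$ show that $M_m$ is
unbounded on $S_p$ for every $p\ne2$.\qed

\paragraph{An unrectifiable singular set.}
Let $\sigma$ send $0,1,2,3$ to $1,3,0,2$, and consider
\[
 E=\Bigl\{\Bigl(\sum_{k\ge1}a_k4^{-k},\ \sum_{k\ge1}\sigma(a_k)4^{-k}\Bigr):
 a_k\in\{0,1,2,3\}\Bigr\}.
\]
The four points $(a,\sigma(a))$ are the vertices of a square, so $E$ is a
similar copy of the four-corner Cantor set. It has positive length and meets
every rectifiable curve in length zero. Each $4$-adic strip over $[0,1]$, in
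either direction, contains exactly one construction square of its own width.
Thus $E$ is $d$-regular for an absolute $d$, and Theorem~\ref{thm:singular}
applies. The same Cantor set in its usual position is a product of infinite
sets, and is not admissible.

\paragraph{Difference symbols.}
If $E=\{(x,y):x-y\in\Xi\}$ for a closed null set $\Xi\subset\RR^n$, then $E$
is regular exactly when $\Xi$ is finite, and one can take $d=C_n\#\Xi$.
In particular, the infinite lacunary singular sets allowed for scalar Fourier
multipliers \cite{BCDFPV} are not admissible here.

\section{Ordered index sets}\label{sec:grid}

Let $X$ and $Y$ be linearly ordered sets, possibly infinite. An
\emph{interval rectangle} is a product of two intervals. A \emph{$t$-grid}
consists of nonempty intervals $I_1<\dots<I_t$ in $X$ and $J_1<\dots<J_t$ in
$Y$; its \emph{cells} are the rectangles $I_i\times J_j$. For a family $\cG$
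of interval rectangles, put
\[
 \|m\|_\cG=\max\Bigl\{\sup|m|,\ \sup_{R\in\cG}\gamma(m|_R)\Bigr\}.
\]

\begin{theorem}\label{thm:grid}
For every family $\cG$ of interval rectangles, the following are equivalent.
\begin{enumerate}
\item[\textup{(i)}] For some $t$, every $t$-grid has a cell contained in a
member of $\cG$.
\item[\textup{(ii)}] For some $p\in(1,\infty)\setminus\{2\}$, every symbol
with $\|m\|_\cG<\infty$ is a bounded Schur multiplier of
$S_p(\ell_2(Y),\ell_2(X))$.
\end{enumerate}
If \textup{(i)} holds, then
\begin{equation}\label{eq:grid}
 \|m\|_{(p)}\le C_t\,p^*\|m\|_\cG,\qquad 1<p<\infty,
\end{equation}
where $C_t$ depends only on $t$. If moreover $m$ has rank at most $r$ on every
member of $\cG$, where $r\ge1$, then
$\|m\|_{(1,\infty)}\le C_t\sqrt r\,\sup|m|$.
\end{theorem}

The grid criterion of the introduction is the case in which $\cG$ consists of
all interval rectangles with $\gamma(m|_R)\le1$. Like the multiplier norm, and
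unlike \eqref{eq:hms}, it is invariant under separate increasing changes of
the two variables.

\subsection{Proof by merging intervals}
A zero-one matrix \emph{contains} a zero-one matrix $P$ if it has a submatrix,
in the inherited order, with a one wherever $P$ has a one. We use the
following theorem of Geneson \cite{Gen}:
\begin{quote}
Let $P'$ be obtained from a permutation matrix by replacing each column with
two adjacent copies of it. There is an integer $c$ such that, for every $a$,
each $a\times a$ zero-one matrix with more than $ca$ ones contains $P'$.
\end{quote}
Let $P_t$ be a permutation matrix of order $t^2$ with a one in each of its
$t^2$ consecutive $t\times t$ blocks. Let $c_t\ge1$ be Geneson's constant for
its doubled matrix $P_t'$, and put $D=3c_t$.

\begin{lemma}\label{lem:merge}
Let $X$ and $Y$ be finite. Suppose that $\cG$ is closed under passing to
interval subrectangles, contains all single rows and columns, and contains a
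cell of every $t$-grid. Then there is a scale system of width at most $D+1$ in
which every far rectangle is a disjoint union of at most $2D+1$ members of
$\cG$.
\end{lemma}
\begin{proof}
Consider partitions of $X$ and $Y$ into intervals. A \emph{run} is a union of
consecutive classes. Call an interval $I\subset X$ \emph{light} if one can
delete at most $D$ column classes so that $I\times J\in\cG$ for every
remaining run $J$. Define light intervals of $Y$ symmetrically. In the
partitions into singletons, all classes are light. We claim that, unless both
partitions are trivial, two adjacent classes can be merged so that all classes
remain light.

Suppose there are $a$ row classes and $b$ column classes. By symmetry, assume
$a\ge b$ and $a\ge2$. Merging two row classes keeps each column class light:
delete the new classes that contain previously deleted ones. It therefore
suffices to find two adjacent row classes with light union. Group the row
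classes into $\lfloor a/2\rfloor$ disjoint adjacent pairs, and suppose that
none of the resulting intervals $I$ is light.

For each such $I$, scan the column classes from left to right. Extend a run
$J$ until $I\times J\notin\cG$, mark its last class, and begin a new run just
after it. Deleting the marked classes leaves only runs with $I\times J\in\cG$.
So each $I$ has more than $D$ marks. The zero-one matrix of marks has more
than $D\lfloor a/2\rfloor\ge c_ta$ ones. After padding with zeros to size
$a\times a$, Geneson's theorem shows that it contains $P_t'$.

Group the rows of this copy of $P_t'$ into $t$ consecutive groups of size $t$,
and its columns into $t$ consecutive groups of size $2t$. The convex hulls of
the groups form a $t$-grid. Each cell contains two marks belonging to the same
$I$. The run $J$ ending at the second mark begins after the first, so the cell
contains the rectangle $I\times J\notin\cG$. Hence no cell belongs to $\cG$.
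This contradiction proves the claim.

Merge until both partitions are trivial, say after $L$ steps. For $k\le L$,
let $N_k$ be the union of the blocks after $k$ steps that do not belong to
$\cG$, and put $N_{L+1}=X\times Y$. Then $N_0=\emptyset$, and the $N_k$
increase because $\cG$ is closed under subrectangles. By lightness, each class
at step $k$ is a side of at most $D$ of the $k$-blocks in $N_k$. Each step
merges one pair, so the width is at most $D+1$. Finally, a far rectangle
consists of at most $D+1$ members of $\cG$ coming from the remaining runs, and
at most $D$ blocks in $\cG$ coming from deleted classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Assume (i), and fix finite subsets $X_0\subset X$ and $Y_0\subset Y$. Let
$\cG_0$ consist of the interval rectangles of $X_0\times Y_0$ that lie in a
member of $\cG$, or have only one row or one column. Taking convex hulls in
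$X$ and $Y$ shows that $\cG_0$ contains a cell of every $t$-grid of
$X_0\times Y_0$. For the system given by Lemma~\ref{lem:merge},
\[
 \omega_m(0)\le(2D+1)\|m\|_\cG .
\]
Theorem~\ref{thm:width} proves \eqref{eq:grid}, and hence (ii). Under the rank
hypothesis, $m$ has rank at most $(2D+1)r$ on every far rectangle, and
Theorem~\ref{thm:weak} applies.

Suppose that (i) fails. For each $t$, choose a $t$-grid with no cell contained
in a member of $\cG$, and set
\[
 m_t=\sum_{i,j=1}^t\Phi_t(i,j)\mathbf 1_{I_i\times J_j}.
\]
An interval that meets three of the $I_i$ contains one of them, and likewise
for the $J_j$. Thus each $R\in\cG$ meets at most two rows of cells or at most
two columns of cells. On $R$, the symbol $m_t$ is then a sum of two symbols of
rank at most one, each bounded by one. It follows that $\|m_t\|_\cG\le2$,
whereas $\|M_{m_t}\|_{S_p\to S_p}\ge t^{|1/p-1/2|}$ by \eqref{eq:fourier}.
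The uniform boundedness principle, in the Banach space defined by
$\|\cdot\|_\cG$, shows that (ii) fails.
\end{proof}

\paragraph{The one-dimensional theorem.}
Let $|m|\le M$ on $\RR^2$. Suppose that its sections are locally absolutely
continuous off the diagonal, with $|x-y|\,|\partial_im|\le M'$ almost
everywhere on each section. Let $\cG$ consist of the rectangles with
$\dist(I,J)\ge\min\{|I|,|J|\}$. If, say, $0<|I|\le\dist(I,J)$ and $x_0\in I$,
then the formula
\[
 m(x,y)=m(x_0,y)+\int_{x_0}^x\partial_1m(u,y)\,du
\]
is a factorization through $\mathbb C\oplus L^2(I)$. It gives
$\|m\|_\cG\le M+M'$. In a $5$-grid, take a shortest interval among the ten,
say $I$, of length $\ell$. We may assume $\ell>0$. If all five $J_j$ were at
distance less than $\ell$ from $I$, then $J_2,J_3,J_4$ would lie between two
points less than $3\ell$ apart, which is impossible. So (i) holds with $t=5$.
With Lemma~\ref{lem:kernels}, this recovers the Schatten estimate of
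\cite[Appendix B]{Mei}, with the same order in $p$.

\paragraph{Removable sets.}
Call $\Sigma\subset X\times Y$ \emph{removable for $S_p$} if every bounded
symbol whose $\gamma$ norms are uniformly bounded on the interval rectangles
disjoint from $\Sigma$ is a Schur multiplier of $S_p$. Say that $\Sigma$
\emph{omits} a permutation $\pi$ of $\{1,\dots,k\}$ if there are no
$x_1<\dots<x_k$ and $y_1<\dots<y_k$ with $(x_i,y_{\pi(i)})\in\Sigma$ for all
$i$. A set meeting every cell of a $k$-grid omits no permutation of length
$k$. Conversely, a copy of $P_t$ in $\Sigma$ produces a $t$-grid all of whose
cells meet $\Sigma$. Theorem~\ref{thm:grid} therefore gives, for
$p\in(1,\infty)\setminus\{2\}$,
\[
 \Sigma\text{ is removable for }S_p
 \quad\Longleftrightarrow\quad
 \Sigma\text{ omits some permutation.}
\]
The diagonal is the simplest case: it omits the transposition of two points.

\paragraph{Scope.}
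Theorems~\ref{thm:singular} and~\ref{thm:grid} characterize singular sets and
testing families. For an individual symbol, their conditions are only
sufficient. For instance, they do not contain the Marcinkiewicz theorem of
Chuah, Liu and Mei \cite{CLM}, whose optimal constant has order $(p^*)^{3/2}$
\cite{LZZ}.

\appendix
\section{From finite matrices to kernels}\label{app:kernels}

Statements of the following kind are standard. We give the short argument
because it also covers the weak trace class, which is not a normed space.

\begin{lemma}\label{lem:kernels}
Let $m$ be a bounded measurable function on $\RR^n\times\RR^n$, and let $Z$ be
a Hilbert--Schmidt operator on $L^2(\RR^n)$. Then
\[
 \|M_mZ\|_p\le\|m\|_{(p)}\|Z\|_p\quad(1<p<\infty),\qquad
 \|M_mZ\|_{1,\infty}\le\|m\|_{(1,\infty)}\|Z\|_1 .
\]
The same holds for kernels with matrix coefficients.
\end{lemma}
\begin{proof}
Singular values are continuous in the $S_2$ norm. Both left-hand sides are
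therefore lower semicontinuous under $S_2$ convergence of $M_mZ$. By
compression, we may assume that the kernel of $Z$ is supported in $Q\times Q$
for a cube $Q$.

Divide $Q$ into congruent cubes of side $\delta$. In each such cube $A$,
choose points $x_A$ and $y_A$ independently and uniformly, and put
$m_\delta=m(x_A,y_B)$ on $A\times B$. Let $\bar m_\delta$ be obtained by
averaging $m$ over the same products. Then
\[
 \mathbb E\,\|m_\delta-m\|_{L^1(Q\times Q)}
 \le2\|\bar m_\delta-m\|_{L^1(Q\times Q)}\longrightarrow0 .
\]
We can thus choose the points so that $m_\delta\to m$ almost everywhere along
a sequence $\delta\to0$. By dominated convergence, $M_{m_\delta}Z\to M_mZ$ in
$S_2$. Each $M_{m_\delta}$ is the amplification of the finite matrix
$(m(x_A,y_B))$ by the Hilbert space $L^2([0,\delta)^n)$. Approximating by
finite-dimensional subspaces of that space, we see that it satisfies both
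inequalities. Let $\delta\to0$. Matrix coefficients only enlarge the
amplifying space.
\end{proof}

\end{document}
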